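\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ric}{\textup{Ric}}
\newcommand{\Vol}{\textup{Vol}}
\newcommand{\diam}{\textup{diam}}
\newcommand{\dist}{\textup{dist}}
\newcommand{\FS}{\textup{FS}}
\newcommand{\Tr}{\textup{Tr}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\grad}[1]{\sqrt{-1}\partial #1\wedge\bar\partial #1}

\begin{document}
\title[The collapsing rate of KRF with singular fibres]
{The Optimal Collapsing Rate of the K\"ahler-Ricci Flow with Singular Fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

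\begin{abstract}
We consider the normalized K\"ahler-Ricci flow on a compact K\"ahler manifold with semi-ample canonical bundle. We prove that every fibre of the canonical fibration, singular or not, has intrinsic diameter at most $C\sqrt{1+t}\,e^{-t/2}$, with $C$ independent of the fibre. This uniform rate is attained on every minimal properly elliptic surface with a fibre of type $I_b$. The flow metric is comparable to the standard reference metric on the whole manifold, up to a power of the larger of $e^{-t}$ and the distance to the singular fibres. This extends the theorem of Fong and Zhang from submersions to all canonical fibrations. We also obtain uniform exponential convergence of the potential.
\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a compact connected K\"ahler manifold of complex dimension $n$ whose canonical bundle $K_X$ is semi-ample. For $\ell$ sufficiently divisible, the sections of $\ell K_X$ define a holomorphic map $X\xrightarrow{\pi}\Sigma$ with connected fibres onto a normal projective variety. We write $\dim_\C\Sigma=m=n-r$ and assume $m\geq1$. The case $r=0$ is allowed. Let $\omega_\Sigma=\ell^{-1}\omega_{\FS}|_\Sigma$, where $\omega_{\FS}$ is the curvature of the Fubini-Study metric on $\mathcal O(1)$. By \cite{TZ}, the normalized K\"ahler-Ricci flow
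\begin{equation}\label{KRF}
\frac{\partial\omega_t}{\partial t}=-\Ric(\omega_t)-\omega_t,\qquad \omega_t|_{t=0}=\omega_0,
\end{equation}
exists for all time, for any K\"ahler metric $\omega_0$. The solution is cohomologous to
\[\hat\omega_t=(1-e^{-t})\omega_\infty+e^{-t}\omega_0,\qquad \omega_\infty=\pi^*\omega_\Sigma .\]

When $\pi$ is a submersion onto a manifold, Fong and Zhang \cite{FZ} proved that $C^{-1}\hat\omega_t\leq\omega_t\leq C\hat\omega_t$, so that the fibres have diameter comparable to $e^{-t/2}$. In general $\Sigma$ is singular, and the fibres may be reducible, non-reduced, or of dimension larger than $r$. Our aim is to find the collapsing rate with no restriction on any of these.

Let $D\subset\Sigma$ be the union of the singular locus of $\Sigma$ and the critical values of $\pi$. Put $\Sigma^\circ=\Sigma\setminus D$ and $X^\circ=\pi^{-1}(\Sigma^\circ)$. Choose sections $s_i$ of some $\mathcal O(l)$ with common zero set $D$, scaled so that $\sigma=\sum|s_i|^2\leq1$. Thus $\sigma$ is bounded above and below by multiples of powers of the distance to $D$. If $D=\emptyset$ we take $\sigma=1$. Functions on $\Sigma$ are identified with their pull-backs. We set
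\[\sigma_t=\max\{\sigma,e^{-t}\},\]
and let $\diam_t$ denote the \emph{intrinsic} diameter of a fibre, measured by the $\omega_t$-length of paths inside that fibre. Our main result is the following.

\begin{theorem}\label{main}
There are constants $C,N>0$ such that on $X\times[0,\infty)$,
\begin{equation}\label{main:metric}
C^{-1}\sigma_t^{N}\,\hat\omega_t\leq\omega_t\leq C\sigma_t^{-N}\,\hat\omega_t .
\end{equation}
Moreover, for every $z\in\Sigma$ and $t\geq0$,
\begin{equation}\label{main:diam}
\diam_t(\pi^{-1}(z))\leq Ce^{-t/2}\sqrt{1+|\log\sigma_t(z)|}\leq C\sqrt{1+t}\;e^{-t/2}.
\end{equation}
\end{theorem}

For $D=\emptyset$, \eqref{main:metric} is the estimate of Fong and Zhang. Their rate $e^{-t/2}$ is not uniform over the fibres in general, and the correction in \eqref{main:diam} is the best possible.

\begin{theorem}\label{sharp}
Let $X$ be a minimal elliptic K\"ahler surface of Kodaira dimension one with a fibre of type $I_b$, $b\geq1$, over the origin of a local coordinate $z$ on $\Sigma$. For every $\omega_0$ there are $C,\delta,R_0>0$ such that
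\[\diam_t(\pi^{-1}(z))\geq C^{-1}e^{-t/2}\sqrt{\log(1/|z|)}\qquad\text{whenever } e^{-\delta t}\leq|z|\leq R_0.\]
Consequently $\sup_{z\in\Sigma}\diam_t(\pi^{-1}(z))\simeq\sqrt{1+t}\;e^{-t/2}$.
\end{theorem}

The study of \eqref{KRF} in the collapsing case goes back to Song and Tian \cite{ST1,ST2}, who proved weak convergence to a generalized K\"ahler-Einstein metric on $\Sigma$. On compact subsets of $X^\circ$ the flow is now well understood. The convergence is uniform by Tosatti-Weinkove-Yang \cite{TWY}, and it is smooth with bounded Ricci curvature by Hein-Lee-Tosatti \cite{HLT}. Both works start from the local form of the Fong-Zhang estimate \cite[Section 6]{FZ}. As in its elliptic model \cite{To}, the constant in that estimate grows like an iterated exponential of a negative power of $\sigma$. In \eqref{main:metric} this growth becomes polynomial, and the bound extends across the singular fibres.

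On the whole of $X$, the scalar curvature is bounded \cite{Z,ST3} and converges uniformly \cite{ZZ}, and Lee-Tosatti-Zhang \cite{LTZ} have proved Gromov-Hausdorff convergence. These results give no collapsing rate for the singular fibres. For finite time singularities, Jian and Song \cite{JS} recently bounded the ambient diameter of every fibre by $C\sqrt{T-t}$. Theorem \ref{sharp} shows that at infinite time the intrinsic diameters need a logarithmic correction. The same square root of a logarithm occurs in the theorem of Li and Tosatti \cite{LT} on Ricci-flat metrics in one-parameter polarized degenerations.

The proof of Theorem \ref{main} has three parts. In Section \ref{sec:fibre} we estimate diameters and potentials on subvarieties, with only logarithmic dependence on their geometry. In Section \ref{sec:base} we prove an oscillation estimate for plurisubharmonic (psh) functions on $\Sigma$, using the fact that its singularities are log terminal. In Section \ref{sec:proof} these are combined to approximate the flow potential, within $C(1+t)e^{-t}$, by a psh potential on the base. This gives a barrier for the Maximum Principle on all of $X$. The argument has two further consequences:
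\begin{enumerate}[(i)]
\item the flow potential converges exponentially fast, uniformly on $X$ (Theorem \ref{convergence}); and
\item on a projective variety with klt singularities, Monge-Amp\`ere potentials with $L^p$ density in the hyperplane class are H\"older continuous (Corollary \ref{holder}).
\end{enumerate}
The first of these is used in Section \ref{sec:sharp} to prove Theorem \ref{sharp}.

\section{Some Estimates along the Fibres}\label{sec:fibre}
Fix a volume form $\Omega$ with $\ddb\log\Omega=\omega_\infty$. Then $\omega_t=\hat\omega_t+\ddb\varphi_t$, where
\begin{equation}\label{MA}
\omega_t^n=e^{-rt}e^{\dot\varphi_t+\varphi_t}\Omega,\qquad\varphi_0=0.
\end{equation}

\noindent{\bf Convention:} $C$ and $N$ are large positive constants and $c$ is a small one. They may vary from one formula to the next, but never depend on $t$ or on the point considered. We write $\Delta=\Tr_{\omega_t}\ddb$ and $\square=\partial_t-\Delta$.

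\medskip
By Song-Tian \cite{ST3} (and \cite{Z} when $r=0$), we have on $X\times[0,\infty)$
\begin{equation}\label{known}
|\varphi_t|+|\dot\varphi_t|+\Tr_{\omega_t}\omega_\infty\leq C.
\end{equation}
The parabolic Schwarz lemma gives a constant $C_1$ such that
\begin{equation}\label{schwarz}
\square\log\Tr_{\omega_t}\omega_0\leq C_1\Tr_{\omega_t}\omega_0+1.
\end{equation}

In the next three statements, $(M,\omega)$ is a compact K\"ahler manifold and $V\subset M$ is an irreducible analytic subset of dimension $j\geq1$ with $\int_V\omega^j\leq C_0$. The constants depend only on $(M,\omega)$ and $C_0$. Integrations by parts are carried out on a resolution $\tilde V$ of $V$.

\begin{lemma}\label{pole}
For $p\in M$ and $0<\rho\leq\frac12$ there is a K\"ahler form $\alpha\in[\omega]$ with $\alpha\geq c\rho^{-2}\omega$ on $B(p,\rho)$ and the following property. If $S=\sum_{i=0}^{j-1}\alpha^i\wedge\omega^{j-1-i}$, then every Lipschitz function $\eta$ on $\tilde V$ satisfies
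\[\Big|\int_V\eta\,(\alpha^j-\omega^j)\Big|^2\leq C\log\frac1\rho\int_V\grad{\eta}\wedge S.\]
\end{lemma}
\begin{proof}
Take coordinates $\zeta$ centred at $p$, multiply $c\log(|\zeta|^2+\rho^2)$ by a fixed cut-off function, and subtract a constant. This gives a function $G$ with $-C\log(1/\rho)\leq G\leq0$ such that $\alpha=\omega+\ddb G$ has the stated positivity. Since $\alpha^j-\omega^j=\ddb G\wedge S$,
\[\int_V\grad{G}\wedge S=\int_V(-G)(\alpha^j-\omega^j)\leq C\log\frac1\rho .\]
Now integrate $\int_V\eta\,\ddb G\wedge S$ by parts and apply Cauchy-Schwarz.
\end{proof}

\begin{proposition}\label{diameter}
Let $h\in C^\infty(M)$ and $\Lambda\geq4$. Suppose that $\omega'=\omega+\ddb h$ satisfies $0<\omega'\leq\Lambda\omega$ when restricted to the regular part of $V$. Then the intrinsic diameter of $(V,\omega')$ is at most $C\sqrt{\log\Lambda}$.
\end{proposition}
\begin{proof}
Let $p$ be a regular point of $V$, and let $\rho=\Lambda^{-1/2}$. We first note that the intrinsic $\omega$-ball of radius $\rho$ about $p$ in $\tilde V$ has $\omega$-volume at least $c\rho^{2j}$. Indeed, take coordinates $\zeta$ centred at $p$, and let $v(s)$ be the volume of the intrinsic $s$-ball for the Euclidean metric. On this ball $|\zeta|\leq s$. Stokes' formula for $(\ddb|\zeta|^2)^j$ therefore gives $2jv(s)\leq sv'(s)$ for almost all $s$ below the size of the chart. Hence $v(s)\geq cs^{2j}$.

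Let $\mathsf d$ be the intrinsic $\omega'$-distance from $p$ on $\tilde V$. For $R\geq2$ put $\eta=\max\{1-\mathsf d/R,0\}$. On the above ball $\mathsf d\leq1$, so $\int_V\eta\,\alpha^j\geq c$, with $\alpha$ as in Lemma \ref{pole}. Also $\grad{\eta}\leq CR^{-2}\omega'$ almost everywhere, and $\int_V\omega'\wedge S=j\int_V\omega^j$. The lemma gives
\[\int_{\{\mathsf d<R\}}\omega^j\geq c-CR^{-1}\sqrt{\log\Lambda}\geq\frac c2\]
when $R$ is a large multiple of $\sqrt{\log\Lambda}$. So the number of disjoint $\omega'$-balls of radius $R$ centred at regular points is bounded. As $\tilde V$ is connected, its diameter is at most $CR$.
\end{proof}

\begin{lemma}\label{skoda}
Suppose that $V$ is smooth, with second fundamental form bounded by $\Lambda\geq1$. Then every $\omega$-psh function $h$ on $V$ satisfies
\[\Vol_\omega\{h<\textstyle\sup_Vh-s\}\leq C\Lambda^2e^{-s/C},\qquad s>0.\]
\end{lemma}
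\begin{proof}
By decreasing approximation \cite{BK} we may assume that $h$ is smooth, with $\sup h=0$. Let $\rho\leq c/\Lambda$. Each geodesic ball $B_p\subset V$ with centre $p$ and radius $\rho$ lies in a holomorphic graph of small slope. These balls have volume comparable to $\rho^{2j}$ and satisfy a uniform Poincar\'e inequality.

For $a\in\mathbb R$ and $R\geq1$, let $\tau$ be the truncation of $(h-a)/R$ to $[-1,1]$. With $\alpha,S$ as in Lemma \ref{pole}, for any $p\in V$,
\begin{equation}\label{energy}
\int_V\grad{\tau}\wedge S=-\frac1R\int_V\tau\,\ddb h\wedge S\leq\frac2R\int_V\omega\wedge S\leq\frac CR.
\end{equation}
Call $a$ \emph{balanced} if $\{h>a\}$ fills exactly half of some $B_p$. In that case $0$ is a median of $\tau$ on $B_p$. Since $S\geq c\rho^{2-2j}\omega^{j-1}$ there, \eqref{energy} and the Poincar\'e inequality bound the mean of $\tau^2$ on $B_p$ by $C/R$. Take $R$ to be a large multiple of $\log(1/\rho)$ and put $\eta=1-|\tau|$. Then $\int_V\eta\,\alpha^j\geq c$, and Lemma \ref{pole} gives $\Vol_\omega\{|h-a|<R\}\geq c/2$.

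These sets are disjoint for $a=-2R,-4R,\dots$. Hence some $a\in[-CR,-2R]$ is not balanced. If $p$ is a maximum point of $h$, then $\{h>a\}$ fills more than half of $B_p$, by the sub-mean value inequality. By continuity and connectedness the same holds for all $p\in V$. Thus $\tau_-=\max\{-\tau,0\}$ vanishes on half of each ball. Summing the Poincar\'e inequality over a cover of bounded multiplicity, and using \eqref{energy}, we get $\int_V\tau_-^2\omega^j\leq C\rho^2$. Therefore
\[\Vol_\omega\{h<-C\log(1/\rho)\}\leq C\rho^2\qquad\text{for all }\rho\leq c/\Lambda,\]
which implies the lemma.
\end{proof}

\begin{remark}
The inequality $\grad{\mathsf d}\leq C\omega'$ was used to estimate distances by Y. Li \cite{L1}. Exponential integrability of functions satisfying such an inequality is studied in \cite{DMV}. For one-parameter degenerations, Skoda inequalities with a logarithmic loss appear in \cite{L2,Ca}. Lemma \ref{skoda} needs no model for the degeneration.
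\end{remark}

We return to the flow. The function $\omega_\infty^m\wedge\omega_0^r/\omega_0^n$ is locally comparable to the sum of the squared moduli of the $m\times m$ minors of $d\pi$, and it vanishes only over $D$. By the Nullstellensatz,
\begin{equation}\label{loj}
\omega_\infty^m\wedge\omega_0^r\geq c\,\sigma^N\omega_0^n .
\end{equation}
So on $X^\circ$ the nonzero singular values of $d\pi$ are at least $c\sigma^N$. It follows that the smooth fibres have second fundamental form at most $C\sigma^{-N}$ in $(X,\omega_0)$. Let $V_0$ be their common volume, and define on $\Sigma^\circ$
\[\Phi_t=V_0^{-1}\pi_*(\varphi_t\,\omega_0^r),\qquad T=V_0^{-1}\pi_*(\omega_0^{r+1}).\]
Evaluating $T$ by means of horizontal lifts, we obtain the first of the two relations
\begin{equation}\label{average}
\begin{gathered}
0\leq T\leq C\sigma^{-N}\omega_\Sigma,\\
(1-e^{-t})\omega_\Sigma+e^{-t}T+\ddb\Phi_t=V_0^{-1}\pi_*(\omega_t\wedge\omega_0^r)\geq0 .
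\end{gathered}
\end{equation}

\begin{lemma}\label{osc}
On $X^\circ$ we have $|\varphi_t-\Phi_t|\leq Ce^{-t}(1+|\log\sigma|)$.
\end{lemma}
\begin{proof}
We may assume $r\geq1$. Restrict $h=e^t\varphi_t$ to a smooth fibre $V$ and subtract its supremum. As in \cite{FZ}, \eqref{known} and \eqref{loj} give on $V$
\[\frac{(\omega_0+\ddb h)^r}{\omega_0^r}=\frac{e^{rt}\omega_t^r\wedge\omega_\infty^m}{\omega_0^r\wedge\omega_\infty^m}\leq C(\Tr_{\omega_t}\omega_\infty)^m\frac{e^{rt}\omega_t^n}{\omega_0^r\wedge\omega_\infty^m}\leq C\sigma^{-N}.\]
We apply Ko\l odziej's iteration \cite{Ko}, and use two standard facts about the Monge-Amp\`ere capacity of $(V,\omega_0)$. First, the extremal function of a Borel set $K$ has supremum at least $(V_0/\textup{Cap}\,K)^{1/r}-1$ \cite{GZ1}. Lemma \ref{skoda} applied to that function gives $\Vol(K)\leq C\sigma^{-N}(\textup{Cap}\,K)^2$. Second, for $a\geq0$ and $0<s\leq1$,
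\[s^r\,\textup{Cap}\{h<-a-s\}\leq\int_{\{h<-a\}}(\omega_0+\ddb h)^r;\]
see \cite{EGZ2}. Hence $v(a)=\Vol\{h<-a\}$ satisfies $v(a+s)\leq C\sigma^{-N}s^{-2r}v(a)^2$. Iterating with $s=1,\frac12,\frac14,\dots$ shows that $v(a+2)=0$ as soon as $v(a)\leq c\sigma^N$. By Lemma \ref{skoda} this holds for $a=C(1+|\log\sigma|)$.
\end{proof}

Since the loss in Lemma \ref{osc} is only logarithmic, the barrier $\log\sigma$ suffices in the Maximum Principle argument of \cite{To,FZ}.

\begin{lemma}\label{regular}
On $X^\circ\times[0,\infty)$ we have $e^{-t}\Tr_{\omega_t}\omega_0\leq C\sigma^{-N}$.
\end{lemma}
\begin{proof}
By \eqref{known} and \eqref{average},
\[\square\big(e^t(\varphi_t-\Phi_t)\big)\geq-Ce^t+e^t(\Tr_{\omega_t}\hat\omega_t+\Delta\Phi_t)\geq\Tr_{\omega_t}\omega_0-Ce^t\sigma^{-N}.\]
Also $\Delta\log\sigma\geq-C\,\Tr_{\omega_t}\omega_\infty\geq-C$. For a constant $A$ to be chosen, let
\[Q=\log(e^{-t}\Tr_{\omega_t}\omega_0)-(C_1+1)e^t(\varphi_t-\Phi_t)+A\log\sigma .\]
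By \eqref{schwarz}, $\square Q\leq-\Tr_{\omega_t}\omega_0+C(1+A)e^t\sigma^{-N}$, with $N$ independent of $A$. On a bounded time interval $Q$ attains its maximum in $X^\circ$. If it does so at a positive time, then at that point Lemma \ref{osc} gives
\[Q\leq\log(1+A)+C(1+|\log\sigma|)+A\log\sigma .\]
For $A$ large we conclude that $Q\leq C$ everywhere. Another use of Lemma \ref{osc} finishes the proof.
\end{proof}

\section{An Oscillation Estimate on the Base}\label{sec:base}
By a theorem of Nakayama \cite{Na} (see also \cite{Am} for projective $X$), the canonical model $\Sigma$ carries an effective $\Q$-divisor $\Delta_\Sigma$ such that $(\Sigma,\Delta_\Sigma)$ is klt. In this section $\Sigma$ may be any normal projective variety of dimension $m$ with this property. We write $L=\mathcal O(1)$ and $\theta=\omega_{\FS}$, also for their pull-backs. Distances on projective varieties are chordal distances in a fixed embedding. They are semialgebraic functions.

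Let $\mu$ be a probability measure on $\Sigma$ such that, for each projective resolution $\nu:Y\to\Sigma$, there are $C,\gamma>0$ with
\begin{equation}\label{measure}
\mu(K)\leq C\,\Vol_Y(\nu^{-1}K)^\gamma\qquad\text{for all Borel sets }K.
\end{equation}
The normalizations of $\theta^m$ and of $\pi_*\omega_0^n$ have this property. Indeed, their densities on $Y$ are bounded by a negative power of the distance to some divisor, and they give mass $O(s^{c})$ to the $s$-neighbourhood of that divisor.

\begin{proposition}\label{base}
For every $C_0\geq1$ there is a constant $C$ with the following property. Let $k\geq2$ be an integer and $W$ a $k\theta$-psh function on $\Sigma$ with $|W|\leq C_0k$. Suppose that for every $k\theta$-psh function $\Psi$,
\begin{equation}\label{stable}
\mu\{\Psi>W\}\leq k^{-C_0}\quad\Longrightarrow\quad\Psi\leq W+C_0\ \text{ on }\Sigma.
\end{equation}
Then $|W(x)-W(x')|\leq C\log k$ whenever $\dist(x,x')\leq k^{-C}$.
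\end{proposition}

The usual regularization of $W$ is available only on a resolution, and it loses a multiple of a K\"ahler form there. The klt condition leaves room to absorb this loss when sections are extended from a suitable exceptional divisor. We will control $W$ near that divisor, and then on a neighbourhood in $\Sigma$. The proof is by induction on subvarieties.

Fix an irreducible subvariety $Z\subset\Sigma$ of dimension $d$, and let $e=m-d$. The divisor in the next lemma is constructed in the same way as the Koll\'ar components of \cite{Xu}.

\begin{lemma}\label{model}
Suppose $Z\neq\Sigma$. There are a projective resolution $\nu:Y\to\Sigma$, a $\Q$-divisor $\Gamma$ on $Y$ with simple normal crossing support, a component $E$ of $\Gamma$ with $\nu(E)=Z$, and an affine open set $U\subset\Sigma$ meeting $Z$, such that:
\begin{enumerate}[(a)]
\item $-(K_Y+\Gamma)$ is $\nu$-ample, and the components of $\Gamma$ with negative coefficient are $\nu$-exceptional. The coefficient of $E$ is $1$. All other components meeting $\nu^{-1}(U)$ have coefficient less than $1$.
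\item $Z\cap U$ is smooth, and there are regular functions $\zeta=(\zeta_1,\dots,\zeta_d)$ on $U$ which restrict to an \'etale map $Z\cap U\to\C^d$. Every stratum of the support of $\Gamma$ contained in $E$ is submersive over $Z\cap U$.
\item There are regular functions $g_1,\dots,g_e$ on $U$, with common zero set $Z\cap U$, which define a morphism $[g]:\nu^{-1}(U)\to\CP^{e-1}$. Every point of $\nu^{-1}(Z\cap U)$ at which $[g]=[1:0:\dots:0]$ lies on $E$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a log resolution of $(\Sigma,\Delta_\Sigma)$ and of the ideal $I_Z$. Write $I_Z\mathcal O_Y=\mathcal O(-F)$ and $K_Y+\Delta_Y=\nu^*(K_\Sigma+\Delta_\Sigma)$. We may assume there is a small effective $\Q$-divisor $G$, with $-G$ being $\nu$-ample, such that $\Delta_Y$, $F$ and $G$ together have simple normal crossing support. Let $\Gamma=\Delta_Y+G+\lambda F$, where $\lambda>0$ is the largest number for which all components whose image contains $Z$ have coefficient at most $1$. After a small perturbation of $G$, equality holds for exactly one such component $E$. It is a component of $F$, so $\nu(E)=Z$. This gives (a) for a small enough $U$.

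For $a$ large, choose a general effective $A'\sim_\Q aL-G-\lambda F$ with small coefficients. Then $G+\lambda F+A'=\nu^*D'$ for an effective $\Q$-Cartier divisor $D'$. The pair $(U,\Delta_\Sigma+D')$ is log canonical, and $E$ has log discrepancy zero. For small $\epsilon>0$, the pair $(U,\Delta_\Sigma+(1-\epsilon)D')$ is therefore klt, and $E$ has log discrepancy less than $1$. By \cite[Corollary 1.4.3]{BCHM}, there is a $\Q$-factorial model, projective and birational over $U$, which contains $E$ and has no other exceptional divisor. On this model a small positive multiple of $-E$ is relatively $\Q$-linearly equivalent to a klt adjoint divisor. So $-E$ has a relative ample model $Y^+\to U$, by \cite[Theorem 1.2]{BCHM}.

The normal variety $Y^+$ is the blow-up of $\mathfrak a=\nu_*\mathcal O(-lE)$, for $l$ sufficiently divisible. The preimage of $Z$ in $Y^+$ has pure codimension one. Passing to an ample model extracts no divisor, so this preimage is the birational transform $E^+$ of $E$. We blow up $Y$ further so that $\nu^{-1}(U)$ maps to $Y^+$. We replace $\Gamma$ by its crepant pull-back plus a small effective exceptional divisor which is relatively anti-ample. This preserves (a).

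The general fibre of $E^+\to Z$ has dimension $e-1$. After shrinking $U$, general elements $g_1,\dots,g_e$ of $\mathfrak a$ therefore generate $\mathfrak a\mathcal O_{Y^+}$. Any component of $\nu^{-1}(Z\cap U)$ other than $E$ maps to a proper closed subset of $E^+$. Its image in $Z\times\CP^{e-1}$ then has dimension at most $m-2$, so it does not contain $(Z\cap U)\times\{v\}$ for a general point $v$. A linear change of the $g_i$ and a further shrinking of $U$ give (c). Generic smoothness gives (b).
\end{proof}

When $Z=\Sigma$, we instead take $\Gamma=\Delta_Y+G$ and $E=Y$. We choose $U$ so that $\nu$ is an isomorphism over it, $\Gamma$ is disjoint from $\nu^{-1}(U)$, and there is an \'etale map $\zeta:U\to\C^m$. There are no functions $g_i$ in this case. In both cases put
\[Z'=Z\setminus U,\qquad Z_\lambda=\{x\in Z:\dist(x,Z')\geq\lambda\},\qquad E_x=E\cap\nu^{-1}(x).\]
We will repeatedly use the \L ojasiewicz inequality in the following form: a positive semialgebraic function of $\lambda$ is bounded below by a power of $\lambda$ as $\lambda\to0$.

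\begin{lemma}\label{nbhd}
There is $N$ such that for all small $\lambda>0$ and all $x\in Z_\lambda$ one can find $R>0$ and an open set $\mathcal U$, with $B(x,\lambda^N)\subset\mathcal U\subset B(x,\lambda)$, for which the following hold.
\begin{enumerate}[(i)]
\item The map $p=(g,\zeta-\zeta(x))$ is a proper finite map of degree at most $N$ from $\mathcal U$ to the polydisc $\{|p_1|<R,\ |p_i|<R^2\text{ for }i\geq2\}$, and $p^{-1}(0)=\{x\}$.
\item Every point of $\nu^{-1}(\mathcal U)$ with $|p_1|\geq R/2$ lies within distance $\lambda$ of $E_x$.
\item $|p|\leq\lambda R^2$ on $B(x,\lambda^N)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $\lambda$. As $Z_\lambda$ is compact, there is $s\leq\lambda$ such that for each $x\in Z_\lambda$ the closed ball $\bar B(x,s)$ lies in $U$ and contains no zero of $p$ other than $x$. Let $\mathcal U$ be the preimage of the polydisc in $B(x,s)$. For $R<1$ small, uniformly in $x$, we have $\mathcal U\subset B(x,s/2)$. Then $p$ is proper on $\mathcal U$, hence finite. Its degree is at most that of $(g,\zeta):U\to\C^m$.

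Suppose that (ii) fails at points $y_i$, for some $x_i\in Z_\lambda$ and $R_i\to0$. Along a subsequence, $x_i\to x$ and $y_i\to y\in\nu^{-1}(x)$. If $Z\neq\Sigma$ then $[g](y)=[1:0:\dots:0]$, so in either case $y\in E_x$. As $E$ is submersive over $Z\cap U$, we get $\dist(y_i,E_{x_i})\to0$, a contradiction. So (ii) holds for $R$ small. Finally choose $s'\in(0,s)$ such that $|p|\leq\lambda R^2$ on $B(x,s')$ for all $x\in Z_\lambda$.

All the conditions imposed on $(\lambda,s,R,s')$ are semialgebraic. The supremum of the admissible $s'$ is thus a positive semialgebraic function of $\lambda$, and it exceeds $\lambda^N$.
\end{proof}

\begin{lemma}\label{local}
For each $A\geq1$ there is a constant $C$, independent of $k$ and $W$, such that the conclusion of Proposition \ref{base} holds for all $x\in Z_{k^{-A}}$ and $x'\in\Sigma$.
\end{lemma}
\begin{proof}
Since $|W|\leq C_0k$, we may assume that $k$ is large. Fix a K\"ahler form $\omega_Y$. Write $\lfloor\Gamma\rfloor=E+P_+-P_-$, omitting $E$ if $Z=\Sigma$, where $P_\pm$ are effective with no common component. Then $P_-$ is exceptional, and $P_+$ is disjoint from $\nu^{-1}(U)$. Let $s_\pm$ be their defining sections. Write $\{\Gamma\}=\sum b_i\Gamma_i$ for the fractional part, and put $J=\prod|s_{\Gamma_i}|^{-2b_i}$.

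By Lemma \ref{model}(b) and the \L ojasiewicz inequality, $|s_+|^{-1}$ and the second fundamental form of $E_x$ are at most $k^C$ on $E_x$. For the same reason, $E_x$ is covered by at most $k^C$ charts, of distortion at most $k^C$, in each of which every $s_{\Gamma_i}$ either is a coordinate or has norm at least $k^{-C}$. As $b_i<1$, there is a fixed $q>1$ such that $\int_{E_x}J^q\leq k^C$. The volume of $E_x$ does not depend on $x$. If $E_x$ is a point, integration over it means evaluation.

\smallskip
\emph{Step 1: extension from $E_x$.} Fix an integer $a$ and $\kappa\in(0,1)$ such that $\mathcal A=aL-K_Y-\Gamma$ has a smooth metric of curvature at least $m\theta+2\kappa\omega_Y$. We claim that for each bounded $(k\theta+\kappa\omega_Y)$-psh function $\Psi$ on $Y$, there is $H\in H^0(\Sigma,(k+a)L)$ with
\begin{equation}\label{extension}
|H(x)|=1,\qquad I:=\int_Y|H|^2|s_-|^2e^{-\Psi}\leq k^C\int_{E_x}Je^{-\Psi}.
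\end{equation}

We use the Ohsawa-Takegoshi-Manivel theorem \cite{De} in the following form. Let $(M,\omega)$ be a projective manifold and $\mathcal G$ a Hermitian line bundle. Let $l_1,\dots,l_j$ be sections of $\mathcal G$, of norm at most one, which vanish transversally along $V$. Let $\mathcal L$ be a line bundle with a singular metric of curvature at least $j\Theta(\mathcal G)+\kappa\omega$. Then a holomorphic section $f$ of $(K_M+\mathcal L)|_V$ has a holomorphic extension $F$ with
\[\int_M|F|^2\leq C(M,\omega,\mathcal G,\kappa)\int_V\frac{|f|^2}{|dl_1\wedge\dots\wedge dl_j|^2},\]
provided that the right side is finite.

In our situation,
\[(k+a)L-P_++P_-=K_Y+E+\{\Gamma\}+\mathcal A+kL,\]
again with $E$ omitted if $Z=\Sigma$. We give $\{\Gamma\}+\mathcal A+kL$ the weight $Je^{-\Psi}$. Choose $d$ general hyperplanes through $x$. By Bertini's theorem their intersection misses $Z'$ and meets $Z$ transversally. We can take this intersection nearly orthogonal to $T_xZ$. Their equations $l_i$ then vanish transversally on $E$, along $E_x$ and finitely many other fibres, and $|dl_1\wedge\dots\wedge dl_d|\geq k^{-C}$ on $E_x$.

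Let $\xi$ be a unit vector in the fibre of $(k+a)L$ at $x$. Take $f=\xi s_-/s_+$ on $E_x$, and $f=0$ on the other fibres. Extend $f$ to $E$ using $\mathcal G=L$, and then to $Y$ using $\mathcal G=\mathcal O(E)$. The first extension is omitted if $d=0$, and the second if $Z=\Sigma$. If $F$ is the result, then $Fs_+/s_-$ has poles only along exceptional divisors. By normality it descends to a section $H$ on $\Sigma$, which satisfies \eqref{extension}. We could equally have multiplied $f$ by any locally constant function on $E_x$. Since $H$ is constant on $E_x$, it follows that $E_x$ is connected.

\smallskip
\emph{Step 2: a pointwise bound.} By \eqref{measure} we can fix $N_1$ such that $\Vol_Y(\nu^{-1}K)\leq3k^{-N_1}$ implies $\mu(K)\leq k^{-C_0}$. Suppose that $\Psi$ also satisfies
\begin{equation}\label{close}
\Vol_Y\{\Psi>W+2\}\leq k^{-N_1}.
\end{equation}
We have $|s_-|\geq k^{-C}$ outside a set of volume $k^{-N_1}$. By Chebyshev's inequality, $|H|^2\leq k^CIe^W$ outside a set of volume $3k^{-N_1}$. So the $k\theta$-psh function
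\[\frac k{k+a}\log\frac{|H|^2}{k^CI}-aC_0\]
is at most $W$ outside that set. By \eqref{stable} and \eqref{extension},
\begin{equation}\label{pointwise}
|H|^2\leq k^Ce^W\int_{E_x}Je^{-\Psi}\qquad\text{everywhere on }\Sigma.
\end{equation}
In particular, the choice $\Psi=W$ gives a section $H_0$ with
\begin{equation}\label{peak}
|H_0(x)|=1,\qquad|H_0|^2\leq k^Ce^{W-W(x)}.
\end{equation}

\smallskip
\emph{Step 3: an upper bound near $E_x$.} For a small fixed $c_0>0$ and $\delta=k^{-N_2}$, consider the Kiselman transform
\[\Psi_0(y)=\inf_{0<\rho<\delta}\Big(\sup_{B(y,\rho)}W+c_0\log\frac\delta\rho\Big),\qquad y\in Y.\]
We claim that there is a $(k\theta+\kappa\omega_Y)$-psh function $\Psi$ with $|\Psi-\Psi_0|\leq1$. Cover $Y$ by finitely many charts in which $\theta=\ddb\chi_i$. In each chart, apply the same transform to $W+k\chi_i$ using Euclidean balls, and subtract $k\chi_i$. The result $\Psi_i$ is $k\theta$-psh by Kiselman's minimum principle \cite{Ki}. The distances involved are uniformly equivalent, so $|\Psi_i-\Psi_0|\leq C(c_0+k\delta)\leq C'c_0$. Choose fixed smooth functions $\tau_i\leq0$, equal to $-1$ near the boundary of the $i$th chart, whose zero sets cover $Y$. Then $\Psi=\max_i(\Psi_i+3C'c_0\tau_i)$ is $(k\theta+Cc_0\omega_Y)$-psh, and it proves the claim if $c_0$ is small.

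We have $W\leq\Psi_0\leq\sup_{B(\cdot,\delta)}W$. By the sub-mean value inequality, this supremum exceeds the mean of $W$ on the coordinate ball of radius $\sqrt\delta$ by at most $Ck\sqrt\delta$. By Jensen's formula, that mean differs from $W$ by $O(k\delta)$ in $L^1$. Hence \eqref{close} holds for $N_2$ large.

Let $\Psi_{\max}=\sup_{E_x}\Psi$, and evaluate \eqref{pointwise} at $x$. Split the integral according to whether $\Psi\geq\Psi_{\max}-s$. Where this fails, use $\Psi\geq W(x)-1$, H\"older's inequality and Lemma \ref{skoda}. We obtain
\[1\leq k^C\big(e^{W(x)-\Psi_{\max}+s}+e^{-s/C}\big).\]
Taking $s$ to be a large multiple of $\log k$ gives $\Psi_0\leq W(x)+C\log k$ on $E_x$. For $y\in E_x$ we have $\sup_{B(y,\rho)}W\geq W(x)$. So a radius $\rho$ which nearly attains the infimum defining $\Psi_0(y)$ satisfies $c_0\log(\delta/\rho)\leq C\log k$. We conclude that, for some $C_2$,
\begin{equation}\label{upper}
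W\leq W(x)+C_2\log k
\end{equation}
on the $k^{-C_2}$-neighbourhood of $E_x$ in $Y$.

\smallskip
\emph{Step 4: conclusion.} Apply Lemma \ref{nbhd} with $\lambda=k^{-A'}$, where $A'>\max\{A,C_2\}$ will be chosen below. In affine coordinates centred at $x$, the standard potential of $(k+a)\theta$ is bounded on $\mathcal U$ independently of $k$. By (ii), \eqref{upper} holds on the part of $\mathcal U$ where $|p_1|\geq R/2$. Any other point of $\mathcal U$ lies on an analytic curve obtained by fixing $p_2,\dots,p_m$, on which $\{|p_1|\leq R/2\}$ is compact. The maximum principle on this curve gives $W\leq W(x)+C\log k$ on all of $\mathcal U$.

Let $h$ be the holomorphic function representing $H_0$ on $\mathcal U$, normalized so that $h(x)=1$. By \eqref{peak}, $|h-1|\leq k^{C_3}$, with $C_3$ independent of $A'$. The elementary symmetric functions of $k^{-C_3}(h-1)$ over the sheets of $p$ are uniformly bounded holomorphic functions on the polydisc. They vanish at $0$, by (i). By (iii) and the Schwarz lemma, they are $O(\lambda)$ on $p(B(x,\lambda^N))$. Hence
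\[|h-1|\leq Ck^{C_3}\lambda^{1/N}\leq\tfrac12\qquad\text{on }B(x,\lambda^N)\]
for $A'$ large. Now \eqref{peak} gives $W\geq W(x)-C\log k$ on this ball.
\end{proof}

\begin{proof}[Proof of Proposition \ref{base}]
We show by induction on $\dim Z$ that the conclusion holds for $x\in Z$ and $x'\in\Sigma$, with a constant depending on $Z$. Suppose that it holds on the components of $Z'$ with constant $C'$. If $\dist(x,Z')<k^{-C'-1}$, compare both $x$ and $x'$ with a point of $Z'$ nearest to $x$. Otherwise apply Lemma \ref{local} with $A=C'+1$. The case $Z=\Sigma$ is the proposition.
\end{proof}

\begin{corollary}\label{holder}
Let $u$ be a bounded $\theta$-psh function on $\Sigma$ with $(\theta+\ddb u)^m=f\theta^m$, where $f\in L^q(\theta^m)$ for some $q>1$. Then $u$ is H\"older continuous on $\Sigma$.
\end{corollary}
\begin{proof}
Let $\mu$ be the normalization of $\theta^m$. The stability estimate of \cite{EGZ2,GZ2} gives $\sup(\psi-u)\leq C\|(\psi-u)_+\|_{L^1(\mu)}^\gamma$ for uniformly bounded $\theta$-psh functions $\psi$. If $\mu\{\psi>u\}\leq\frac12$, then $\max\{\psi,u\}$ is uniformly bounded, by compactness. So $W=ku$ satisfies \eqref{stable} for all $k\geq2$, with a fixed $C_0$. Apply Proposition \ref{base} with $k$ comparable to $\dist(x,x')^{-1/C}$.
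\end{proof}

\begin{remark}
On manifolds, the Kiselman transform is used for H\"older estimates in \cite{DDG}. On singular varieties, H\"older continuity was proved in smoothable cases by Guo-Ko\l odziej-Song-Sturm \cite{GKSS}, and for the generalized K\"ahler-Einstein potential in \cite{LTZ}. Those proofs also use holomorphic sections, but they rely on a partial $C^0$-estimate coming from a lower Ricci bound. No such bound is available for the function to which we apply Proposition \ref{base} below.
\end{remark}

\section{Proof of Theorem \ref{main}}\label{sec:proof}
From now on $\mu$ denotes both $\omega_0^n/\int_X\omega_0^n$ and its push-forward to $\Sigma$. We start with a stability estimate which is uniform in $t$. The proof is a known comparison with an auxiliary equation; compare \cite{GLZ}.

\begin{lemma}\label{stability}
If $\psi$ is $\omega_\Sigma$-psh and $\mu\{\psi>\varphi_t\}\leq\delta$, where $0<\delta\leq\frac12$, then
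\[\psi\leq\varphi_t+C\big(e^{-t}+\delta^{\frac1{2n}}\big)\qquad\text{on }X.\]
\end{lemma}
\begin{proof}
By compactness, $\sup\psi\leq C$. Replacing $\psi$ by $\max\{\psi,\inf\varphi_t\}$, we may assume that $|\psi|\leq C$. The set $K=\{\psi\geq\varphi_t+e^{-t}\}$ is compact, with $\mu(K)\leq\delta$. Choose a smooth $f>0$ with $\int f\,d\mu=1$, $\int f^2d\mu\leq C$, and $f\geq c\delta^{-1/2}$ on $K$. By Yau's theorem we can solve
\[(\hat\omega_t+\ddb\xi)^n=\Big(\int_X\hat\omega_t^n\Big)f\mu,\qquad\sup\xi=0.\]
The $L^\infty$-estimate of \cite{EGZ1,DP} bounds $|\xi|$ in terms of $\|f\|_{L^2}$, uniformly in $t$.

Let $\lambda=A\delta^{1/2n}$, with $A$ a large constant. We may assume $\lambda<1$. Consider a maximum point of the upper semicontinuous function
\[(1-\lambda)(1-e^{-t})\psi+\lambda\xi-\varphi_t.\]
There a smooth function touches $\psi$ from above, and so $\omega_t\geq\lambda(\hat\omega_t+\ddb\xi)$. By \eqref{MA} and \eqref{known}, $\lambda^nf\leq C$ at this point. For $A$ large the point cannot lie in $K$. So the maximum is at most $C(e^{-t}+\lambda)$.
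\end{proof}

Let $w_t$ be the largest $\omega_\Sigma$-psh function on $\Sigma$ whose pull-back is at most $\varphi_t$. It exists because $\varphi_t$ is continuous and $\Sigma$ is normal, and it satisfies $|w_t|\leq C$.

\begin{proposition}\label{envelope}
There is $\alpha>0$ such that for all $t\geq0$ and $x,x'\in\Sigma$,
\begin{gather}
0\leq\varphi_t-w_t\leq C(1+t)e^{-t}\quad\text{on }X,\label{approx}\\
|w_t(x)-w_t(x')|\leq C\dist(x,x')^\alpha+C(1+t)e^{-t}.\label{modulus}
\end{gather}
\end{proposition}
\begin{proof}
Suppose that $\psi$ is $\omega_\Sigma$-psh and $\mu\{\psi>w_t\}\leq k^{-2n}$, where $2\leq k\leq2e^t$. Since $w_t\leq\varphi_t$, Lemma \ref{stability} gives $\psi-C/k\leq\varphi_t$. By maximality, $\psi\leq w_t+C/k$. Thus $W=k\ell w_t$ satisfies the hypotheses of Proposition \ref{base}, with a fixed $C_0$. For all integers $k$ in this range,
\[|w_t(x)-w_t(x')|\leq Ck^{-1}\log k\qquad\text{if }\dist(x,x')\leq k^{-C}.\]
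This implies \eqref{modulus}.

Next we construct a competitor for $w_t$. Let $Y\to\Sigma$ be a resolution which is an isomorphism over $\Sigma^\circ$. Pushing forward $\omega_0^{r+1}$ from a modification of $X$ extends $T$ to a closed positive current on $Y$. Since $\omega_\Sigma$ is big on $Y$, the class $A[\omega_\Sigma]-[T]$ contains a positive current for $A$ large. So there is an $A\omega_\Sigma$-psh function $q\leq0$ on $\Sigma$, independent of $t$, with $A\omega_\Sigma+\ddb q\geq T$ on $\Sigma^\circ$. By \eqref{average},
\[\psi=\frac{\Phi_t+e^{-t}q}{1+Ae^{-t}}\]
is $\omega_\Sigma$-psh on $\Sigma^\circ$. It is bounded above, so it extends to $\Sigma$. Lemma \ref{osc} gives
\[-Ce^{-t}(1-\log\sigma-q)\leq\psi-\varphi_t\leq Ce^{-t}(1-\log\sigma).\]
For $N$ large, the set $\{\sigma<e^{-N(1+t)}\}$ has measure at most $\frac12e^{-2nt}$. Lemma \ref{stability} therefore shows that $\psi-C(1+t)e^{-t}\leq\varphi_t$ everywhere, and this function is at most $w_t$. Hence
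\[\varphi_t\leq w_t+Ce^{-t}(1+t-\log\sigma-q)\qquad\text{on }X^\circ.\]

Average this inequality over a coordinate ball of radius $\rho=e^{-N'(1+t)}$ centred at an arbitrary point $p\in X$. The function $\log\sigma+q$ is quasi-psh on $X$, so its mean is at least $-C\log(1/\rho)$. For $N'$ large, \eqref{modulus} bounds the mean of $w_t$ by $w_t(\pi(p))+C(1+t)e^{-t}$. Since $\ddb\varphi_t\geq-C\omega_0$, the value $\varphi_t(p)$ exceeds the mean of $\varphi_t$ by at most $C\rho^2$. This proves \eqref{approx}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $t_0\geq1$, and put $t_1=t_0-e^{-t_0}$ and $\Lambda=(C_1+1)e^{t_0}$. On $X\times(t_1,t_0]$ consider
\[Q=\log\big((t-t_1)\Tr_{\omega_t}\omega_0\big)-\Lambda\big(\varphi_t-(1-e^{-t_1})w_{t_0}\big).\]
By \eqref{approx} and the bound on $\dot\varphi_t$, the second term has absolute value at most $Ct_0$. The function $Q$ is upper semicontinuous and tends to $-\infty$ as $t\to t_1$, so it attains a maximum. At that point a smooth function touches the $\omega_\infty$-psh function $w_{t_0}$ from above. Using \eqref{schwarz} and $\square\varphi_t=\dot\varphi_t-n+\Tr_{\omega_t}\hat\omega_t$, we get there
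\begin{align*}
0&\leq\frac1{t-t_1}+C_1\Tr_{\omega_t}\omega_0+C\Lambda-\Lambda\Tr_{\omega_t}\big(\hat\omega_t-(1-e^{-t_1})\omega_\infty\big)\\
&\leq\frac1{t-t_1}+Ce^{t_0}-\Tr_{\omega_t}\omega_0 .
\end{align*}
So $(t-t_1)\Tr_{\omega_t}\omega_0\leq C$ at the maximum point, and $Q\leq Ct_0$ everywhere. Evaluating at $t=t_0$ gives $\Tr_{\omega_{t_0}}\omega_0\leq e^{Ct_0}$ on $X$.

Together with Lemma \ref{regular}, this shows that $e^{-t}\Tr_{\omega_t}\omega_0\leq C\sigma_t^{-N}$ for all $t\geq0$. By \eqref{known}, we obtain the lower bound in \eqref{main:metric}. Next, $\hat\omega_t^n\geq e^{-nt}\omega_0^n$, and $\hat\omega_t^n\geq ce^{-rt}\sigma^N\omega_0^n$ by \eqref{loj}. Hence $\omega_t^n\leq C\sigma_t^{-N}\hat\omega_t^n$. The upper bound in \eqref{main:metric} follows after increasing $N$.

For the diameter, we claim that every fibre is a union of boundedly many irreducible analytic sets of bounded $\omega_0$-volume. We prove this for the fibres of $\pi|_{X'}$, where $X'\subset X$ is any irreducible analytic subset, by induction on $\dim X'$. Take a resolution of $X'$. Over a dense Zariski open subset of $\pi(X')$ it is a proper submersion, and no component of a fibre lies in the exceptional set. The number of components and their total volume are constant there. The remaining fibres lie in a proper analytic subset of $X'$, to which the induction applies.

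Let $V$ be one of these sets in $\pi^{-1}(z)$, of positive dimension. Since $\omega_\infty$ vanishes on $V$, we have there
\[0<e^t\omega_t=\omega_0+\ddb(e^t\varphi_t)\leq C\sigma_t(z)^{-N}\omega_0 .\]
Proposition \ref{diameter} gives $\diam_t(V)\leq Ce^{-t/2}\sqrt{1+|\log\sigma_t(z)|}$. The fibre is connected, so adding these bounds proves \eqref{main:diam}.
\end{proof}

\section{The Rate of Convergence at Time Infinity}
For a bounded $\omega_\Sigma$-psh function $\psi$, let
\[\mathcal M(\psi)=\tbinom nr(\omega_\infty+\ddb\psi)^m\wedge\omega_0^r .\]
The generalized K\"ahler-Einstein metric of \cite{ST2} is $\omega_{GKE}=\omega_\Sigma+\ddb u$, where $u$ is the bounded $\omega_\Sigma$-psh solution of $\pi_*\mathcal M(u)=\pi_*(e^u\Omega)$. It is smooth on $\Sigma^\circ$. For submersions, the following result is in \cite[Section 4]{FZ}.

\begin{theorem}\label{convergence}
There is $\gamma>0$ such that $\sup_X|\varphi_t-u|\leq Ce^{-\gamma t}$.
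\end{theorem}
\begin{proof}
Write $\eta=(1+t)e^{-t}$, $w=w_t$, and $\theta_s=\hat\omega_t+s\ddb\varphi_t$ for $s\in[0,1]$. We claim that if $h$ is a difference of two uniformly bounded $\omega_\Sigma$-psh functions, then
\begin{equation}\label{weak}
\begin{aligned}
e^{rt}\int_Xh\,\theta_s^n&=\int_Xh\,\mathcal M(sw)+O(\eta),\\
ne^{(r-1)t}\int_Xh\,\omega_0\wedge\theta_s^{n-1}&=r\int_Xh\,\mathcal M(sw)+O(\eta).
\end{aligned}
\end{equation}
By \eqref{approx}, $\theta_s$ differs from $\theta_s'=(1-e^{-t})(\omega_\infty+s\ddb w)+e^{-t}\omega_0$ by $\ddb$ of a function of size $O(\eta)$. Move this $\ddb$ onto $h$. The current $\ddb h$ is a difference of positive currents in $[\omega_\infty]$. The intersection numbers $e^{rt}[\omega_\infty][\hat\omega_t]^{n-1}$ and $e^{(r-1)t}[\omega_\infty][\omega_0][\hat\omega_t]^{n-2}$ are bounded. So replacing $\theta_s$ by $\theta_s'$ costs $O(\eta)$. Expanding the powers of $\theta_s'$ then gives \eqref{weak}.

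Put $y=\varphi_t-u$, $v=y+\dot y$ and $\Omega'=e^u\Omega$, so that $e^{rt}\omega_t^n=e^v\Omega'$. Take $h=\max\{w,u\}-u$. By the comparison principle on $\Sigma$, $\int h(\mathcal M(w)-\mathcal M(u))\leq0$. Hence \eqref{approx} and \eqref{weak} give
\[\int_Xy_+(y+\dot y)\,\Omega'\leq\int_Xy_+(e^v-1)\,\Omega'\leq C\eta .\]
Integrating in time, we find $\int_Xy_+^2\,\Omega'\leq C\eta$.

For the negative part of $y$ we use the Monge-Amp\`ere energies
\[E(t)=e^{rt}\int_0^1\!\!\int_X\varphi_t\,\theta_s^n\,ds,\qquad\mathcal E(\psi)=\int_0^1\!\!\int_X\psi\,\mathcal M(s\psi)\,ds.\]
By \eqref{weak}, $E(t)=\mathcal E(w)+O(\eta)$. By the concavity of $\mathcal E$,
\begin{equation}\label{concave}
\int_X(w-u)\mathcal M(w)\leq\mathcal E(w)-\mathcal E(u)\leq\int_X(w-u)\,\Omega'.
\end{equation}
Differentiation gives
\[E'=\int_X\dot\varphi_te^v\Omega'+\int_0^1\!\!\int_X\varphi_t\big(re^{rt}\theta_s^n+ne^{(r-1)t}(\omega_\infty-\omega_0)\wedge\theta_s^{n-1}\big)ds.\]
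The term containing $\omega_\infty$ has mass $O(e^{-t})$. In the other two terms of the double integral we may replace $\varphi_t$ by $w$, and then they cancel up to $O(\eta)$ by \eqref{weak}. Moreover $\dot\varphi_t=v-y$, and $\int ve^v\Omega'\geq\int(e^v-1)\Omega'=O(\eta)$. Using \eqref{weak} and \eqref{concave}, we obtain
\[E'\geq-\int_X(w-u)\mathcal M(w)-C\eta\geq-\big(E-\mathcal E(u)\big)-C\eta .\]
Thus $E-\mathcal E(u)\geq-C(1+t)\eta$, and \eqref{concave} gives $\int_Xy\,\Omega'\geq-C(1+t)\eta$. Altogether, $\|y\|_{L^1}\leq Ce^{-t/3}$.

Letting $t\to\infty$ in \eqref{modulus}, we see that $u$ agrees almost everywhere with a H\"older continuous function. As $u$ is quasi-psh, the two agree everywhere. (This recovers the H\"older estimate of \cite{LTZ}.) Averaging $y$ over balls of radius $\rho$ in $X$, and using Proposition \ref{envelope}, we get
\[\sup_X|y|\leq C(\rho^\alpha+\eta+\rho^{-2n}e^{-t/3}).\]
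Take $\rho=ce^{-t/(12n)}$.
\end{proof}

\section{Sharpness on Elliptic Fibrations}\label{sec:sharp}
We compare $\omega_t$ with a semi-flat metric over discs which approach the singular fibre exponentially fast. The rescaling property of semi-flat forms is used here as in \cite{GTZ} and \cite[Section 5]{FZ}.

\begin{proof}[Proof of Theorem \ref{sharp}]
A change of the coordinate $z$ affects only the constants. By Kodaira's description \cite{Kod}, we may assume that the nearby smooth fibres are $\C_\xi/(\mathbb Z+\tau\mathbb Z)$, with $\tau=\frac b{2\pi\sqrt{-1}}\log z$. A neighbourhood of the singular fibre is covered by bounded charts with coordinates
\[\big(z^{-j}e^{2\pi\sqrt{-1}\xi},\ z^{j+1}e^{-2\pi\sqrt{-1}\xi}\big).\]
Fix $z_0$ with $R=|z_0|$ small, and work over the disc $B=\{|z-z_0|\leq R/2\}$. The charts show that, on a fundamental domain, the matrix of $\omega_0$ in the coordinates $(z,\xi)$ is bounded by a power of $1/R$. So are its inverse and its derivatives of any fixed order.

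Define
\[\omega_{SF}=\ddb\frac{\kappa(\textup{Im}\,\xi)^2}{\textup{Im}\,\tau}\geq0,\qquad\omega_B=\sqrt{-1}dz\wedge d\bar z,\qquad\beta_t=\omega_B+e^{-t}\omega_{SF},\]
where the constant $\kappa$ is chosen so that $\omega_{SF}$ and $\omega_0$ give the fibres the same area. The maps $\xi\mapsto\xi+a+a'\tau$, with $a,a'\in\mathbb R$, preserve $\beta_t$. On the universal cover, the substitution $\xi\mapsto e^{t/2}\xi$ takes $\beta_t$ to $\beta_0$. So the curvature of $\beta_t$ can be computed from $\beta_0$ along $\xi=0$. It is bounded by $R^{-N}$, independently of $t$.

Solve $\omega_0+\ddb f=\omega_{SF}$ on each fibre, with $f$ of mean zero for the flat metric. This is a Poisson equation on a flat torus, and Fourier series give $\|f\|_{C^2(\pi^{-1}B)}\leq R^{-N}$. The form $\omega_0+\ddb f-\omega_{SF}$ vanishes on the fibres, so it is bounded below by $-\frac12\omega_{SF}-R^{-N}\omega_B$. Also $\omega_{GKE}\geq c\,\omega_B$, by letting $t\to\infty$ in \eqref{known}.

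We may assume $\gamma\leq\frac12$ in Theorem \ref{convergence}. Let $e^{-\delta t_0}\leq R\leq R_0$, where $\delta$ is small compared with $\gamma/N$. By decreasing $R_0$ we can make $t_0$ as large as needed. Put $\Lambda=e^{\gamma t_0}$. On $\pi^{-1}(B)\times[t_0-1,t_0]$ we have $\omega_t=\tilde\omega_t+\ddb\psi$, where, for some $c_1>0$,
\begin{gather*}
\tilde\omega_t=(1-e^{-t})\omega_{GKE}+e^{-t}(\omega_0+\ddb f)\geq2c_1\beta_t,\\
\psi=\varphi_t-(1-e^{-t})u-e^{-t}f,\qquad\Lambda|\psi|+|\dot\psi|\leq C.
\end{gather*}
Consider
\[Q=\log\Tr_{\omega_t}\beta_t-\Lambda\big(\psi+c_1|z-z_0|^2+t_0-t\big).\]
Since $\partial_t\beta_t\leq0$, the parabolic Schwarz lemma gives
\[\square Q\leq(R^{-N}-c_1\Lambda)\Tr_{\omega_t}\beta_t+C\Lambda\leq\Lambda\Big(C-\frac{c_1}2\Tr_{\omega_t}\beta_t\Big).\]
By Theorem \ref{main}, $\log\Tr_{\omega_t}\beta_t\leq Ct_0$. So on the parabolic boundary $Q\leq Ct_0-c\Lambda R^2\leq0$. The Maximum Principle gives $Q\leq C$.

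Evaluating at $z=z_0$ and $t=t_0$, we find $\omega_{t_0}\geq ce^{-t_0}\omega_{SF}$ on $\pi^{-1}(z_0)$. This flat torus has $\omega_{SF}$-diameter at least $c\sqrt{\textup{Im}\,\tau(z_0)}\geq c\sqrt{\log(1/R)}$, which proves the first assertion. The second follows by taking $|z|=e^{-\delta t}$ for large $t$ and using \eqref{main:diam}.
\end{proof}

\section{Remarks}
The power of $\sigma_t$ in \eqref{main:metric} cannot in general be replaced by a slower function, such as a power of $|\log\sigma_t|$. Near a multiple fibre of multiplicity $j\geq2$ on an elliptic surface, the equation for $u$ gives $\omega_{GKE}\geq c|z|^{-2+2/j}\omega_\Sigma$. Any upper bound for $\omega_t$ passes to this limit as $t\to\infty$.

Hein, Lee and Tosatti \cite{HLT} conjecture that the Ricci curvature of $\omega_t$ is bounded on all of $X$. By \eqref{KRF}, this would imply $e^{-Ct}\omega_0\leq\omega_t\leq e^{Ct}\omega_0$. Theorem \ref{main} establishes this consequence of the conjecture, but not the Ricci bound itself.

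We have not determined the best exponents $N$ and $\gamma$. Theorem \ref{sharp} shows that \eqref{main:diam} is optimal both in its dependence on $z$ and in its uniform rate. It does so by means of smooth fibres, and we do not claim a matching lower bound for the singular fibre itself.

\end{document}
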